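\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{theo*}{Theorem}
\theoremstyle{definition}
\newtheorem*{remas*}{Remarks}
\newtheorem*{NB}{N.B}
\def\N{\mathbb N}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\A{\mathbb A}
\def\fB{\mathfrak B}\def\fu{\mathfrak u}\def\ff{\mathfrak f}\def\fn{\mathfrak n}
\def\cM{\mathcal M}\def\cL{\mathcal L}\def\cS{\mathcal S}\def\cP{\mathcal P}\def\cC{\mathcal C}
\def\e{\mathbf e}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Tor}{Tor}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\val}{val}\DeclareMathOperator{\gr}{gr}
\def\IC{\mathrm{IC}}

\begin{document}
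\title{Kazhdan--Lusztig polynomials associated with affine Kac--Moody groups and simple modules at roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\mathfrak g$ be an affine Kac--Moody algebra and $\zeta$ be a root of unity of odd order $\ell$. The weights of $\mathfrak g$, shifted by $\rho$ and divided by $\ell$, are points of the standard apartment of a masure. Using reflections in its walls, we attach Kazhdan--Lusztig polynomials to pairs of such points.

Under mild conditions on $\ell$, and whenever the shifted level is prime to $\ell$, we prove that these polynomials exist, that their coefficients are nonnegative, and that they give the characters of the simple highest weight modules of the quantum affine algebra at $\zeta$. This extends Lusztig's character formula to affine Kac--Moody algebras.
\end{abstract}

\tableofcontents

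\section{Introduction}

\subsection{Context}

\paragraph{Reductive groups and Lusztig's character formula}
Let $W^v$ be the Weyl group of a split reductive group and $Y$ be its coroot lattice. The group $W^v\ltimes Y$ acts on an apartment of the Bruhat--Tits building. It is a Coxeter group, and its Kazhdan--Lusztig polynomials have three fundamental properties: they come from an involution, they are Poincar\'e polynomials of intersection cohomology, and they compute characters. The last property is Lusztig's formula for quantum groups at a root of unity, proved by Kazhdan--Lusztig \cite{KL} and Kashiwara--Tanisaki \cite{KT}. It can also be written with the generic and periodic polynomials of \cite{L80,Ka}, for which the fundamental alcove is replaced by a chamber at infinity.

\paragraph{Kazhdan--Lusztig polynomials in the Kac--Moody setting}
For a Kac--Moody group, the building becomes a masure \cite{GR}, the group $W^v\ltimes Y$ is no longer a Coxeter group, and $W^v$ has no longest element. Muthiah \cite{Mu} proposed to define $R$-polynomials by counting points in the masure. Bardy-Panse, H\'ebert and Rousseau \cite{BHR} introduced twin masures for this purpose, and H\'ebert and Philippe \cite{HP} used them to construct $R$-polynomials in every type. The involution identity needed to pass to Kazhdan--Lusztig polynomials is left open in \cite{HP}. More recently, Davis, Losev and Morton-Ferguson \cite{DLM} constructed a bar operation on a completed Hecke algebra. They leave open whether it is an involution, and they show that its analogue in level zero is not. These works prove neither positivity nor a character formula.

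\paragraph{Quantum affine algebras at roots of unity}
By analogy with the reductive case, the polynomials of an affine Kac--Moody group should compute the characters of the simple highest weight modules of a quantum affine algebra at a root of unity. The Shapovalov determinant is known \cite{DK,Da}, and Chari and Jing \cite{CJ} treated the modules of level one. To our knowledge, no character formula was known for general levels.

\subsection{Content of this paper}

Let $\mathfrak g$ be of affine type, twisted or not, with positive roots $\Delta^+$ and minimal imaginary root $\delta$. Let $\zeta$ have order $\ell$, subject to Assumption \eqref{H}. For $\mathfrak g$ untwisted of type $A$, $D$ or $E$, this assumption says that $\ell\geq3$ is odd and prime to the Coxeter number $h$. We call an integral weight $\lambda$ \emph{non-critical} if $(\lambda+\rho,\delta)$ is prime to $\ell$. In the case just mentioned, $(\lambda+\rho,\delta)$ is the level of $\lambda$ plus $h$. Let $L(\lambda)$ be the simple module of highest weight $\lambda$ over the algebra generated by the $E_i,F_i,K_i^{\pm1}$ at $\zeta$.

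For a positive real root $\gamma$, let $\tau_\gamma$ lower a weight by reflecting it in the nearest wall of direction $\gamma$, and set $\theta_\gamma=(\tau_\gamma-v)/(1-v\tau_\gamma)$. The positive real roots are the disjoint union of the inversion sets of two infinite reduced words. Multiplying the $\theta_\gamma$ along these words gives two unitriangular matrices $\Theta_+$ and $\Theta_-$. Our $R$-polynomials are the entries of $R=\Theta_+\overline{\Theta_-}^{\,-1}$, where $\bar v=v^{-1}$. Each entry is a finite sum over chains of reflections. We prove the following (see Theorem \ref{main}).

\begin{theo*}
On the set of non-critical weights:
\begin{enumerate}
\item We have $R\overline R=1$. There is a unique unitriangular matrix $P$, with off-diagonal entries in $v\Z[v]$, such that $P=R\overline P$.
\item The entries of $P(v)$ and of $P(-v)^{-1}$ have nonnegative coefficients. The entries of $P$ are local intersection cohomology polynomials on finite dimensional varieties.
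\item For every non-critical $\lambda$,
\[
\ch L(\lambda)=\prod_{\gamma\in\Delta^+}\Big(\frac{1-e^{-\ell\gamma}}{1-e^{-\gamma}}\Big)^{\mult\gamma}\ \sum_{\mu\le\lambda}P_{\mu,\lambda}(-1)\,e^\mu .
\]
\end{enumerate}
\end{theo*}

The characters of the simple integrable modules of Lusztig's algebra with divided powers follow, at the same levels (Corollary \ref{integrable}).

The proof compares two chains of lattices in a deformed baby Verma module. Each chain crosses one real wall at a time. A determinant computation shows that the imaginary wall contributes nothing at a non-critical level, so that the two chains become dual to each other in the limit. We then realize the lattices by mixed perverse sheaves on a space of coloured divisors. Purity identifies their weight filtrations with radical filtrations, and this shows that crossing the wall $\gamma$ acts by $\theta_\gamma$.

Several ideas come from earlier work. The operators $\theta_\gamma$ are those of Lusztig \cite{L80}, and the pair of infinite words is that of Beck \cite{Be}. Twisted baby Verma modules were used to compute Loewy series by Andersen and Kaneda \cite{AK}, and their deformations by Andersen, Jantzen and Soergel \cite{AJS}. The realization of modules by sheaves is due to Bezrukavnikov, Finkelberg and Schechtman \cite{BFS} and, in the generality we need, to Kapranov and Schechtman \cite{KS}. The comparison of weights with radicals follows \cite{BB,BGS}, and Sawin \cite{Sa} used the purity of similar sheaves to study multiple Dirichlet series.

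\begin{remas*}
\begin{enumerate}
\item Our polynomials are the analogues of the generic and periodic ones. They are attached to rational points of the apartment and to a sector germ. Those proposed in \cite{Mu,BHR,HP} are attached to local chambers. We do not prove a comparison between the two families, nor the Birkhoff decomposition conjectured in \cite{BHR}.
\item We do not treat critical levels or indefinite type. The argument that removes the imaginary wall does not apply there.
\end{enumerate}
\end{remas*}

In section \ref{s2}, we define the $R$-polynomials and state the main theorem.

In section \ref{s3}, we compute the character and the sum formula of a baby Verma module.

In section \ref{s4}, we construct the two chains of lattices.

In section \ref{s5}, we pass to perverse sheaves and study their weights.

In section \ref{s6}, we prove the main theorem.

In section \ref{s7}, we work out an example for affine $\mathrm{SL}_2$.

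\section{Standard apartment and $R$-polynomials}\label{s2}

\subsection{Affine root systems}

Let $(a_{ij})_{i,j\in I}$ be an indecomposable Kac--Moody matrix of affine type and $\mathfrak g$ be its Kac--Moody algebra, with positive part $\fn$. Let $X$ be a weight lattice containing free simple roots $\alpha_i$ and fundamental weights $\Lambda_i$, with $\langle\alpha_j,\alpha_i^\vee\rangle=a_{ij}$. Set $\rho=\sum\Lambda_i$, $Q=\bigoplus\Z\alpha_i$ and $Q^+=\bigoplus\N\alpha_i$. We write $\mu\le\lambda$ if $\lambda-\mu\in Q^+$. The Weyl group $W^v$ is generated by the simple reflections $r_i$, and $\Phi^+\subset\Delta^+$ is the set of positive real roots.

Let $d_i$ be the coprime positive integers making $(d_ia_{ij})$ symmetric. Define the invariant pairing $X\times Q\to\Z$ by $(\lambda,\alpha_i)=d_i\langle\lambda,\alpha_i^\vee\rangle$. We fix $\zeta\in\C^*$ of order $\ell$ and assume:
\begin{equation}\label{H}
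\ell\text{ is odd},\quad \ell>-a_{ij}\text{ for all }i,j,\quad \ell\text{ is prime to every }d_i\text{ and to }(\rho,\delta).
\end{equation}
Then $\mult(\ell j\delta)=\mult(j\delta)$ for $j\geq1$, because $\ell$ is prime to the order of the twist. Real roots are primitive in $Q$, and every $W^v$-stable subset of $Q^+$ lies in $\N\delta$. The set of non-critical weights is stable under translation by $Q$.

\subsection{Reflection in the nearest wall}

For $\gamma\in\Phi^+$ and $\lambda\in X$, let $n_\gamma(\lambda)\in\{0,\dots,\ell-1\}$ be the residue of $\langle\lambda+\rho,\gamma^\vee\rangle$ modulo $\ell$. Set
\[
\tau_\gamma\lambda=\lambda-n_\gamma(\lambda)\gamma .
\]
The space $\A=X\otimes\mathbb R$, with walls $\gamma^\vee(x)\in\Z$, is the standard apartment of the masure of the Langlands dual group. If $\lambda$ is represented by $(\lambda+\rho)/\ell\in\A$, then $\tau_\gamma$ is the reflection in the nearest wall of direction $\ker\gamma^\vee$ on the negative side.

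We consider matrices $(a_{\mu,\lambda})$ over $\Z[v^{\pm1}]$, indexed by non-critical weights, with $a_{\mu,\lambda}=0$ unless $\mu\le\lambda$. We write them as operators $\e_\lambda\mapsto\sum_\mu a_{\mu,\lambda}\e_\mu$. Products involve only finite sums. Set $\theta_\gamma\e_\lambda=\e_\lambda$ if $n_\gamma(\lambda)=0$, and otherwise
\begin{equation}\label{theta}
\theta_\gamma\e_\lambda=\frac{\tau_\gamma-v}{1-v\tau_\gamma}\,\e_\lambda
=-v\,\e_\lambda+(1-v^2)\sum_{j\ge1}v^{j-1}\e_{\tau_\gamma^j\lambda}.
\end{equation}

\begin{NB}
This operator is a count in rank one. In a tree of valency $q+1$, fix a line and a point $x$ of it which is not a vertex. Among the points that retract to $x$ from one end, one retracts to $x$ and $(q-1)q^{j-1}$ retract to $\tau^{2j-1}x$ from the other end. Give the weight $q^{-1/2}=-v$ to each reflection. The generating series is then $(-v)^{-1}\theta$ times the Gindikin--Karpelevich factor $(1-v^2\tau^2)/(1-\tau^2)$.
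\end{NB}

\subsection{$R$-polynomials and the main theorem}\label{words}

Let $r_{i_1}r_{i_2}\cdots$ be an infinite reduced word. Set $w_k=r_{i_1}\cdots r_{i_k}$ and $\gamma_k=w_{k-1}\alpha_{i_k}$. Define
\[
\Theta_k\e_\lambda=(-v)^{-a_k(\lambda)}\,\theta_{\gamma_1}\cdots\theta_{\gamma_k}\e_\lambda,
\qquad a_k(\lambda)=\#\{j\le k\mid n_{\gamma_j}(\lambda)\ne0\}.
\]
This matrix is unitriangular, and $(\Theta_k-\Theta_{k-1})\e_\lambda$ involves only weights $\le\lambda-\gamma_k$. Each entry is therefore eventually constant, and $\Theta_k$ has a limit $\Theta$.

We call two infinite reduced words \emph{opposite} if their sets of roots $\{\gamma_k^+\}$ and $\{\gamma_k^-\}$ form a partition of $\Phi^+$. Such words exist. Indeed, take a translation $t\in W^v$ that fixes no real root, and repeat a reduced word for $t$, respectively for $t^{-1}$. These infinite words are reduced, since the length of $t^n$ is $|n|$ times that of $t$. As $t\gamma-\gamma$ is a nonzero multiple of $\delta$, each $\gamma\in\Phi^+$ occurs in exactly one of them.

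Choose two opposite words, let $\Theta_\pm$ be the corresponding limits, and set
\[
R=\Theta_+\,\overline{\Theta_-}^{\,-1}.
\]
The next statement involves the negative part $\fB$ of the small quantum group and its baby Verma modules $M(\lambda)$, which are defined in \ref{small}.

\begin{theo}\label{main}
Assume \eqref{H}. On the set of non-critical weights:
\begin{enumerate}
\item The matrix $R$ is independent of the two words, and $R\overline R=1$. There is a unique unitriangular $P$, with off-diagonal entries in $v\Z[v]$, such that $P=R\overline P$.
\item We have $P_{\mu,\lambda}=\sum_{j\ge0}\dim\Tor_j^{\fB}(\C,L(\lambda))_\mu\,v^j$. This is the Poincar\'e polynomial of a stalk of the intersection complex $\IC_\lambda$ of section \ref{s5}.
\item The matrix $P(-v)^{-1}$ has entries in $\N[v]$. Its $(\mu,\lambda)$ entry at $v=1$ is $[M(\lambda):L(\mu)]$.
\item We have $\ch L(\lambda)=\ch\fB\cdot\sum_\mu P_{\mu,\lambda}(-1)e^\mu$, where
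\begin{equation}\label{chB}
\ch\fB=\prod_{\gamma\in\Delta^+}\Big(\frac{1-e^{-\ell\gamma}}{1-e^{-\gamma}}\Big)^{\mult\gamma}.
\end{equation}
\end{enumerate}
\end{theo}

\section{Study of the baby Verma modules}\label{s3}

\subsection{The small quantum affine algebra}\label{small}

{\bf (1)} Let $(x_i)_{i\in I}$ generate a free algebra, with $x_i$ of degree $\alpha_i$. For a parameter $q$, it has a twisted coproduct $\mathrm{co}$, for which the $x_i$ are primitive, and a symmetric form $(\ ,\ )$ for which product and coproduct are adjoint \cite[1.2]{L93}. We normalize it by $(x_i,x_i)=1$. The \emph{Nichols algebra} $\fB$ is the quotient by the radical of this form at $q=\zeta$. It is free as a right module over its subalgebra $\C[x_i]/(x_i^\ell)$. We write $\ch\fB=\sum_\beta\dim\fB_\beta\,e^{-\beta}$, and similarly for other $Q^+$-graded algebras.

The algebra $\fu$ has generators $E_i,F_i,K_i^{\pm1}$. The $K_i$ commute, the $E_i$ and the $F_i$ each satisfy the relations of $\fB$, and
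\[
K_iE_jK_i^{-1}=\zeta^{(\alpha_i,\alpha_j)}E_j,\qquad K_iF_jK_i^{-1}=\zeta^{-(\alpha_i,\alpha_j)}F_j,\qquad
[E_i,F_j]=\delta_{ij}\frac{K_i-K_i^{-1}}{\zeta^{d_i}-\zeta^{-d_i}}.
\]
It has a triangular decomposition, and an anti-involution exchanging $E_i$ and $F_i$ and fixing $K_i$. Because $\ell>-a_{ij}$, it has Lusztig automorphisms $T_i$ \cite{He}. We only use that $T_i$ acts by $r_i$ on degrees and on the group generated by the $K_j$.

\medskip\noindent
{\bf (2)} Modules are $X$-graded, with finite dimensional weight spaces, and $K_i$ acts in weight $\mu$ by $\zeta^{(\mu,\alpha_i)}$. The \emph{baby Verma module} $M(\lambda)$ is generated by a highest weight vector $\eta$ of weight $\lambda$, and is free over the copy of $\fB$ generated by the $F_i$. It has a unique maximal submodule, with quotient $L(\lambda)$. Twisting a module by $T_i$ applies $r_i$ to its weights and does not change its submodules.

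\medskip\noindent
{\bf (3)} Set $\cS=\C[[s]]$ and choose an injective homomorphism $\xi:Q\to\C$. In a \emph{deformed} module the weight spaces are finitely generated $\cS$-modules, and $K_i$ acts by $\zeta^{(\mu,\alpha_i)}\exp(s\xi(\alpha_i))$. Let $\cM_0(\lambda)$ be the deformed baby Verma module and $V(\lambda,\xi)=\cM_0(\lambda)[s^{-1}]$. They carry a symmetric contravariant form with $\langle\eta,\eta\rangle=1$.

\subsection{A determinant}

Let $\mathbf f$ be Lusztig's algebra with divided powers over $\C[q^{\pm1}]$. Its specialization at $q=1$ is $U(\fn)$, and $\mathbf f_\beta$ is free of rank $\mathsf p(\beta)=\dim U(\fn)_\beta$. Let $\ff$ be the subalgebra generated by the $x_i$ in its specialization $\mathbf f_\zeta$. Then $\fB$ is a quotient of $\ff$. We use the following theorem of Lusztig \cite[35.1.8, 35.4.2, 35.5.2]{L93}.

\medskip\noindent
(Fr) The elements $x_i^{(\ell)}$ generate a copy of $U(\fn)$ in $\mathbf f_\zeta$. We have $[x_i^{(\ell)},\ff]\subset\ff$, and multiplication $U(\fn)\otimes\ff\to\mathbf f_\zeta$ is bijective.

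\medskip\noindent
In particular $\ch\ff$ is the right side of \eqref{chB}.

Let $c_i$ be indeterminates, and write $c^\gamma=\prod c_i^{n_i}$ for $\gamma=\sum n_i\alpha_i$. Let $\sigma$ be the anti-automorphism fixing the $x_i$, and let $\mathrm{mul}$ be the product. In degree $\beta$, set
\begin{equation}\label{Psi}
\Psi=\sum_{0\le\gamma\le\beta}(-1)^{\mathrm{ht}\,\gamma}q^{(\gamma,\gamma-2\rho)/2}\,c^\gamma\ \mathrm{mul}\circ(1\otimes\sigma)\circ\mathrm{co}_{\beta-\gamma,\gamma}.
\end{equation}
This defines compatible operators on the free algebra, on $\mathbf f$, on $\ff$ and on $\fB$. Expanding on words gives
\begin{equation}\label{rec}
\Psi(1)=1,\qquad \Psi(x_iy)=x_i\Psi(y)-c_i\,q^{(\alpha_i,\deg y)}\Psi(y)x_i.
\end{equation}
Let $c_i$ be the eigenvalue of $K_i^{-2}$ on a highest weight vector $\eta$. The commutation formula \cite[3.1.6]{L93} shows that the operator applied to $\Psi(y)$ in \eqref{rec} is, up to a unit, the adjoint of $E_i$. Consequently
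\begin{equation}\label{form}
\langle y\eta,y'\eta\rangle=u_\beta\,(\Psi y,y')
\end{equation}
in degree $\beta$, for a unit $u_\beta$.

The next formula is the quantum Kac--Kazhdan determinant \cite{DK,Da}. We recall the argument in our normalization.

\begin{lemm}\label{det}
We have
\[
\det(\Psi\mid\mathbf f_\beta)=\prod_{\gamma\in\Delta^+}\prod_{n\ge1}\big(1-c^\gamma q^{(\gamma,n\gamma-2\rho)}\big)^{\mult(\gamma)\,\mathsf p(\beta-n\gamma)}.
\]
\end{lemm}

\begin{proof}
At $q=1$, the operator $\Psi$ preserves the PBW filtration. On the associated graded algebra it is the algebra endomorphism multiplying $\mathfrak g_\gamma$ by $1-c^\gamma$. This proves the formula at $q=1$.

For generic $q$, a zero of the determinant gives a singular vector in a Verma module, of some depth $\beta'>0$. The quantum Casimir operator then gives $c^{\beta'}q^{(\beta',\beta'-2\rho)}=1$. The determinant has constant term $1$. It is therefore a product of factors $1-\omega c^\gamma q^{(\gamma,n\gamma-2\rho)}$, with $\gamma\in Q^+$ primitive, $n\geq1$ and $\omega^n=1$.

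Setting $q=1$ shows that either $\gamma=\delta$, or $\gamma\in\Phi^+$ and $\omega=1$. It also determines the factors with $\gamma=\delta$, since their power of $q$ does not depend on $n$. For the other factors, put $c_i=q^{-2(\Lambda,\alpha_i)}$ and let $q\to1$. By \eqref{form}, the leading term is proportional to the classical Shapovalov determinant. There the linear form $(\gamma,2\Lambda+2\rho-n\gamma)$ has exponent $\mathsf p(\beta-n\gamma)$ \cite{KK}.
\end{proof}

\begin{lemm}\label{valu}
Let $\val$ be a valuation of $\C[c_i\mid i\in I]$, trivial on $\C^*$ and finite on the binomials below. Then
\begin{multline}\label{sumval}
\sum_\beta\val\det(\Psi\mid\ff_\beta)\,e^{-\beta}\\
=\ch\ff\cdot\sum_{\gamma\in\Delta^+}\mult(\gamma)\sum_{n\ge1}
\Big(\val\big(1-c^\gamma\zeta^{(\gamma,n\gamma-2\rho)}\big)e^{-n\gamma}-\val\big(1-c^{\ell\gamma}\big)e^{-n\ell\gamma}\Big).
\end{multline}
\end{lemm}

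\begin{proof}
Filter $\mathbf f_\zeta$ by the number of factors $x_i^{(\ell)}$. This filtration is compatible with the product, with $\sigma$, and with the coproduct, since $x_i^{(\ell)}$ is primitive modulo $\ff\otimes\ff$. By (Fr), the associated graded is $U(\fn)\otimes\ff$. By \eqref{Psi} and since $\ell$ is odd, $\Psi$ induces on it the tensor product of two operators: the operator $\Psi$ on $U(\fn)$ with $q=1$ and parameters $c_i^\ell$, and the operator $\Psi$ on $\ff$. Take determinants, and apply Lemma \ref{det} at $q=\zeta$ and at $q=1$.
\end{proof}

\subsection{Character and sum formula}

The determinant of $\Psi$ on $\fB_\beta$ divides its determinant on $(\mathbf f_\zeta)_\beta$. As $\xi$ is injective, Lemma \ref{det} and \eqref{form} show that the form on $V(\lambda,\xi)$ is nondegenerate. So $V(\lambda,\xi)$ is simple. A \emph{lattice} in it is a graded $\fu\otimes\cS$-submodule which is an $\cS$-lattice in every weight space. We write $\cM^\vee$ for the dual of a lattice $\cM$.

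\begin{prop}\label{sum}
\begin{enumerate}
\item The twist of $V(\lambda,\xi)$ by $T_i$ is $V(r_i\lambda+(\ell-1)\alpha_i,\xi\circ r_i)$. Its highest weight vector is $F_i^{\ell-1}\eta$.
\item We have $\fB=\ff$. Thus \eqref{chB} holds.
\item Let $\lambda$ be non-critical. Set $b_\gamma=0$ if $n_\gamma(\lambda)=0$, and $b_\gamma=(e^{-n_\gamma(\lambda)\gamma}-e^{-\ell\gamma})/(1-e^{-\ell\gamma})$ otherwise. Then
\[
\ch\big(\cM_0(\lambda)^\vee/\cM_0(\lambda)\big)=\ch M(\lambda)\cdot\sum_{\gamma\in\Phi^+}b_\gamma .
\]
\end{enumerate}
\end{prop}

\begin{proof}
(1) Each $T_i(E_j)$ kills $F_i^{\ell-1}\eta$, because the weight space it would be sent to is zero. We obtain a nonzero map between the two modules, and both are simple.

(2) By (1), $e^{(\ell-1)\rho}\ch\fB$ is $r_i$-invariant. So is $e^{(\ell-1)\rho}\ch\ff$, by its product formula. Dividing $\ch\fB$ and $\ch\ff$ by $1+e^{-\alpha_i}+\dots+e^{-(\ell-1)\alpha_i}$ gives two $r_i$-invariant units of $\Z[e^{\pm\alpha_i}][[e^{-\alpha_j}\mid j\ne i]]$. Hence $\ch\fB/\ch\ff$ is $W^v$-invariant, and it is supported on $-\N\delta$.

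Suppose that $\ff\to\fB$ has a kernel, and take $y\neq0$ in it of minimal degree. This degree is $j\delta$ for some $j\geq 1$. The kernel is a coideal, so $y$ is primitive by minimality. By \eqref{Psi}, $\Psi y=y+c^{j\delta}y'$ with $y'$ independent of $c$. By \eqref{rec}, $\Psi y=0$ when all $c_i=1$. Thus $\Psi y=(1-c^{j\delta})y$, and $\det(\Psi\mid\ff_{j\delta})$ vanishes on the hypersurface $c^\delta=1$.

Apply \eqref{sumval} to the order of vanishing along this hypersurface. The real roots contribute nothing. For $\gamma=k\delta$, the second valuation is $1$. The first is $1$ if $\ell\mid k$ and $0$ otherwise, since $2(\rho,\delta)$ is prime to $\ell$. As $\mult(\ell k\delta)=\mult(k\delta)$, all terms cancel. This is a contradiction.

(3) Take $c_i=\zeta^{-2(\lambda,\alpha_i)}\exp(-2s\xi(\alpha_i))$ and let $\val$ be the order in $s$. By (2) and \eqref{form}, the required character is $e^\lambda$ times \eqref{sumval}. The second valuation in \eqref{sumval} is always $1$. The first is $1$ if $\ell$ divides $n(\gamma,\gamma)-2(\lambda+\rho,\gamma)$, and $0$ otherwise.

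For $\gamma=k\delta$, this condition is $\ell\mid k$, because $\lambda$ is non-critical. So the imaginary terms cancel as in (2). For $\gamma$ real, the condition is $n\equiv n_\gamma(\lambda)$ modulo $\ell$, and the contribution is $b_\gamma$.
\end{proof}

\section{Chains of lattices}\label{s4}

\subsection{Crossing a simple wall}\label{simple}

Fix $i\in I$ and set $n=n_{\alpha_i}(\lambda)$. For $1\le j<\ell$, the vector $E_iF_i^j\eta\in\cM_0(\lambda)$ is a multiple of $F_i^{j-1}\eta$. The coefficient is a unit of $\cS$, except for $j=n$, where it is $s$ times a unit.

If $n=0$, then $F_i^{\ell-1}\eta$ generates $\cM_0$, and we set $\cM_1=\cM_0$.

If $n\ne0$, let $\cM_1$ be generated by $s^{-1}F_i^{\ell-1}\eta$. Then $s\cM_1\subset\cM_0\subset\cM_1$. The submodule $s\cM_1/s\cM_0$ of $M(\lambda)$ is generated by the singular vector $F_i^n\eta$. Set
\[
N(\lambda)=M(\lambda)/\fB F_i^n\eta .
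\]
Since $\fB$ is free over $\C[F_i]/(F_i^\ell)$, we have $\fB F_i^n\simeq\fB/\fB F_i^{\ell-n}$. Therefore
\[
\cM_1/\cM_0\simeq s\cM_1/s\cM_0\simeq N(\lambda-n\alpha_i),
\qquad
(1-e^{-\ell\alpha_i})\ch N(\lambda-n\alpha_i)=(e^{-n\alpha_i}-e^{-\ell\alpha_i})\ch M(\lambda).
\]
The head $L(\lambda-n\alpha_i)$ of this submodule occurs once in $M(\lambda)$, because the weight space $M(\lambda)_{\lambda-n\alpha_i}$ is a line.

In both cases, Proposition \ref{sum}(1) shows that the twist of $\cM_1$ by $T_i$ is a deformed baby Verma module.

\subsection{Following a reduced word}\label{chain}

Take an infinite reduced word, with notation as in \ref{words}. Repeating \ref{simple} in the successive twists of $V(\lambda,\xi)$ gives lattices
\[
\cM_0(\lambda)\subset\cM_1(\lambda)\subset\cM_2(\lambda)\subset\cdots.
\]
Set $M_k(\lambda)=\cM_k/s\cM_k$. Its twist by $T_{i_1}\cdots T_{i_k}$ is $M(\lambda_k)$, where
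\[
\lambda_k=w_k^{-1}\big(\lambda-(\ell-1)\rho\big)+(\ell-1)\rho .
\]
In particular $M_k(\lambda)$ has a unique maximal submodule. We have $n_{\alpha_{i_k}}(\lambda_{k-1})=n_{\gamma_k}(\lambda)$ and $\tau_{\alpha_{i_k}}\lambda_{k-1}=(\tau_{\gamma_k}\lambda)_{k-1}$.

So $\cM_k=\cM_{k-1}$ if $n_{\gamma_k}(\lambda)=0$. Otherwise, let $N_k(\lambda)$ be the image of $M_{k-1}(\lambda)\to M_k(\lambda)$. Untwisting \ref{simple} gives exact sequences
\begin{gather}
0\to N_k(\tau_{\gamma_k}\lambda)\to M_{k-1}(\lambda)\to N_k(\lambda)\to0,\label{ex1}\\
0\to N_k(\lambda)\to M_k(\lambda)\to N_k(\tau_{\gamma_k}\lambda)\to0.\label{ex2}
\end{gather}
The last term of \eqref{ex2} is $\cM_k/\cM_{k-1}$, and multiplication by $s$ identifies it with the first term of \eqref{ex1}. Its head occurs once in $M_{k-1}(\lambda)$, and
\begin{equation}\label{jump}
(1-e^{-\ell\gamma_k})\ch(\cM_k/\cM_{k-1})=\big(e^{-n_{\gamma_k}(\lambda)\gamma_k}-e^{-\ell\gamma_k}\big)\ch M(\lambda).
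\end{equation}
Thus every $\cM_k$ has top weight space $\cS\eta$. Since $\eta$ generates $\cM_0$, it follows that $\cM_k\subset\cM_0^\vee$.

\subsection{Opposite words}

\begin{prop}\label{meet}
Let $\lambda$ be non-critical, and let $\cM_k^\pm$ be the lattices of two opposite words. Then $\cM_k^+\subset(\cM_k^-)^\vee$. Suppose that every positive real root $\le\beta$ is some $\gamma_j^\pm$ with $j\le k$. Then these two lattices agree in all weights $\ge\lambda-\beta$.
\end{prop}

\begin{proof}
Let $\eta'$ be the generator of $\cM_k^-$ constructed above, and $\epsilon$ be its weight. For $\gamma=\gamma_j^+$, the root $(w_k^-)^{-1}\gamma$ is positive. As $\eta'$ is a highest weight vector of the twisted module, $\epsilon+n\gamma$ is not a weight of $V(\lambda,\xi)$ for $n>0$. Taking the coefficient of $e^\epsilon$ in \eqref{jump}, we find that $\cM_k^+$ and $\cM_0$ agree in weight $\epsilon$. Hence
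\[
\langle\cM_k^+,\cM_k^-\rangle=\langle\cM_k^+,\eta'\rangle=\langle\cM_0,\eta'\rangle\subset\cS .
\]
This proves the inclusion. The quotient $\cM_0^\vee/(\cM_k^-)^\vee$ has the same character as $\cM_k^-/\cM_0$. By Proposition \ref{sum}(3) and \eqref{jump},
\[
\ch\big((\cM_k^-)^\vee/\cM_k^+\big)=\ch M(\lambda)\cdot\sum_\gamma b_\gamma,
\]
where $\gamma$ runs over the positive real roots other than the $\gamma_j^\pm$, $j\le k$. None of them is $\le\beta$.
\end{proof}

\section{Perverse sheaves and weights}\label{s5}

\subsection{Coloured divisors}

Fix $\lambda\in X$ and $\beta=\sum\beta_i\alpha_i\in Q^+$. Set
\[
\Sigma=\{\mu\mid\lambda-\beta\le\mu\le\lambda\},\qquad Z=Z^\beta=\prod_i\mathrm{Sym}^{\beta_i}(\C).
\]
A point of $Z$ is a divisor of degree $\beta$ with coefficients in $Q^+$. For $\mu\in\Sigma$, let $j_\mu:Z_\mu\to Z$ be the locus where the coefficient of $0$ is exactly $\lambda-\mu$. It is the space of divisors of degree $\beta-(\lambda-\mu)$ on $\C^*$. We have $Z_\nu\subset\overline{Z_\mu}$ if and only if $\nu\le\mu$.

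Let $Z_\mu^\circ\subset Z_\mu$ be the smooth open subset where the nonzero points are distinct. It carries a local system of free $\cS/s^m$-modules of rank one, with the following monodromies:
\begin{itemize}
\item $-\zeta^{(\alpha_i,\alpha_i)}$ for exchanging two points of colour $i$;
\item $\zeta^{2(\alpha_i,\alpha_j)}$ for moving a point of colour $i$ around one of colour $j\ne i$;
\item $\zeta^{-2(\mu,\alpha_i)}\exp(-2s\xi(\alpha_i))$ for moving a point of colour $i$ around $0$.
\end{itemize}
Let $\cP_\mu^m$ be its intersection complex on $Z_\mu$, and set $\IC_\mu=j_{\mu!*}\cP_\mu^1$. The $\IC_\mu$ are simple perverse sheaves with distinct supports.

\subsection{Localization}

We use the following theorem of Kapranov and Schechtman \cite[\S3.3]{KS}. Let $\mathcal V$ be a $\C$-linear abelian braided monoidal category with exact tensor product.

\medskip\noindent
(KS) Graded bialgebras $H=\bigoplus_{n\ge0}H_n$ in $\mathcal V$ with $H_0=\mathbf 1$ are equivalent to factorizable systems of $\mathcal V$-valued perverse sheaves $\mathcal F_n$ on the $\mathrm{Sym}^n(\C)$, constructible for the stratification by multiplicities. Factorization identifies $\mathcal F_n$ near $\sum n_jz_j$ with the external product of the $\mathcal F_{n_j}$, compatibly with the braiding. The object $H_n$ is obtained from $\mathcal F_n$ by an exact functor of vanishing cycles, which is faithful on sheaves supported on the main diagonal. The stalk and the costalk at the origin are computed by the parts of degree $n$ of the bar and cobar complexes of $H$. Nichols algebras correspond to intersection complexes.

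\begin{prop}\label{loc}
There is an exact functor $\cL$ to perverse sheaves on $Z$, defined on deformed modules with weights $\le\lambda$ which are killed by a power of $s$. It kills the modules with no weight in $\Sigma$. For $\mu\in\Sigma$,
\[
\cL(\cM_0(\mu)/s^m)=j_{\mu!}\cP_\mu^m,\qquad
\cL(\cM_0(\mu)^\vee/s^m)=j_{\mu*}\cP_\mu^m,\qquad
\cL(L(\mu))=\IC_\mu .
\]
At a point of $Z_\mu^\circ$, the stalk of $\cL(N)$ in degree $-\dim Z_\mu-j$ is $\Tor_j^{\fB}(\C,N)_\mu$.
\end{prop}

\begin{proof}
Add a colour $\bullet$, with $(\bullet,\alpha_i)=(\alpha_i,\bullet)=-(\lambda,\alpha_i)$ and $(\bullet,\bullet)=\xi(\bullet)=0$. Let $\mathcal V$ consist of finite dimensional $(Q\oplus\Z\bullet)$-graded spaces with a nilpotent operator $s$ of degree zero. This operator acts on tensor products by the Leibniz rule. The braiding is
\[
y\otimes y'\longmapsto\zeta^{(\deg y,\deg y')}\ e^{-s\xi(\deg y)}y'\otimes e^{-s\xi(\deg y')}y .
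\]
Put $N_{\lambda-\gamma}$ in degree $\bullet+\gamma$, so that $x_i$ braids with $N$ through $K_i^{-1}$. The action of the $F_i$, and the coaction dual to the action of the $(\zeta^{d_i}-\zeta^{-d_i})K_i^{-1}E_i$, make $N$ a Yetter--Drinfeld module over $\fB$. The compatibility condition is the commutation relation of $\fu$. So the biproduct $H=T(N)\#\fB$ of its tensor algebra with $\fB$ is a connected graded bialgebra in $\mathcal V$; see \cite{HS} for this construction. Its part of degree one in $\bullet$ is $N\otimes\fB$.

Apply (KS). The component of a given coloured degree lifts to the space of coloured divisors. Off the main diagonal, this follows by induction from factorization. Over the main diagonal, the finite map forgetting the colours is bijective, so extending a perverse sheaf across it is the same gluing problem upstairs and downstairs.

Take the component of degree $\bullet+\beta$. Restrict it to the slice where the point of colour $\bullet$ is $0$, and shift by $[-1]$. This slice is transverse to the translations, so the result $\cL(N)$ is perverse. Exactness follows by induction on $\beta$. Indeed, by factorization any failure of exactness is supported on the main diagonal, and it is killed by the vanishing cycle functor, whose value is a component of $N\otimes\fB$.

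In degree one in $\bullet$, the bar complex of $H$ computes
\[
\C\otimes^L_{\fB}(N\otimes\fB)\otimes^L_{\fB}\C\,[1]=\C\otimes^L_{\fB}N\,[1].
\]
With factorization, this gives the formula for the stalks. It also shows that all stalks along $Z_\mu$ vanish if $\Tor^{\fB}(\C,N)_\mu=0$. Dually, the costalks along $Z_\mu$ vanish if the cohomology of $N$ for the algebra generated by the $E_i$ has no weight $\mu$.

If all weights of $N$ are $\le\mu$, then $\cL(N)$ is supported on $\overline{Z_\mu}$. On $Z_\mu$ it is locally the tensor product of $N_\mu$ with the intersection complex of $\fB$. If $N_\mu=\cS/s^m$, the braiding gives the monodromies of $\cP_\mu^m$. Now $\cM_0(\mu)/s^m$ is free for the $F_i$, and $\cM_0(\mu)^\vee/s^m$ is cofree for the $E_i$. This gives the first two identities. The third follows by taking the image of the canonical map between them for $m=1$.
\end{proof}

\subsection{Purity}

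Fix an isomorphism $\C\simeq\overline{\mathbb Q}_p$. The sheaves we consider are iterated extensions of the $\IC_\mu$, which come from local systems of finite order. By \cite[\S6.1]{BBD}, we may regard them as sheaves on the same variety over the algebraic closure of a suitable finite field.

The local system defining $\IC_\mu$ is a Kummer sheaf. We normalize its Frobenius structure so that $\IC_\mu$ is pure of weight $0$. The local system defining $\cP_\mu^m$ is its tensor product with a unipotent logarithmic sheaf, pulled back from $\mathbb G_m^I$ by the product of the points of each colour. So $\cP_\mu^m$ is mixed, Frobenius rescales $s$, and $s$ lowers weights by $2$.

A mixed perverse sheaf has a weight filtration $W$. Morphisms are strict for it, and its layers are geometrically semisimple \cite[5.3.5, 5.3.8]{BBD}. Below, subobjects, heads and $\Ext$ groups are taken over the algebraic closure.

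\begin{lemm}\label{pure}
Let $\mu\ne\nu$ be in $\Sigma$.
\begin{enumerate}
\item At a point of $Z_\nu^\circ$, the stalk of $\IC_\mu$ in degree $n$ is pure of weight $n$.
\item The space $\Ext^1(\IC_\mu,\IC_\nu)$ is pure of weight $1$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) We may assume $\nu<\mu$. Addition of disjoint divisors is \'etale. So, up to a pure lisse twist, $\IC_\mu$ is near this point the pullback of the corresponding intersection complex on $Z^{\mu-\nu}$ near its origin. The latter complex is equivariant for a positive power of the dilation action. By the contraction principle, its stalk at the origin equals its global cohomology. In degree $n$, the stalk has weights $\le n$ and the cohomology has weights $\ge n$.

(2) Let $\iota$ be the inclusion of the intersection of the two supports. If neither support contains the other, then $\iota^*\IC_\mu\in{}^pD^{\le-1}$ and $\iota^!\IC_\nu\in{}^pD^{\ge1}$, so the space is zero. If $\nu<\mu$, it equals $\Hom({}^pH^{-1}\iota^*\IC_\mu,\IC_\nu)$. This injects into the corresponding $\Hom$ at a point of $Z_\nu^\circ$, which has weight $1$ by (1). The remaining case follows by Verdier duality, since the proof of (1) also applies to the inverse monodromies.
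\end{proof}

\subsection{Weights and radicals}

Consider the category of undeformed modules with weights $\le\lambda$. Let $\cC$ be its Serre quotient by the modules with no weight in $\Sigma$. Its objects have finite length, its simple objects are the $L(\mu)$ for $\mu\in\Sigma$, and $\cL$ factors through it. Contragredient duality acts on $\cC$ and fixes the simple objects. If a module has a unique maximal submodule, with quotient $L(\mu)$ for $\mu\in\Sigma$, then it has a simple head in $\cC$.

\begin{prop}\label{rad}
Let $N\in\cC$.
\begin{enumerate}
\item The functor $\cL$ gives a bijection from the subobjects of $N$ to those of $\cL(N)$.
\item Suppose that $\cL(N)$ has a mixed structure. If $N$ has a simple head, of weight $a$, then $W_{a-j}\cL(N)=\cL(\rad^jN)$ for all $j\geq0$. If $N$ has a simple socle, then $W$ is, up to a shift, its socle filtration.
\end{enumerate}
\end{prop}

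\begin{proof}
(1) Let $E$ be an extension in $\cC$ with quotient $L(\mu)$ and subobject $L(\nu)$. If $\nu\not>\mu$, then $\mu$ is a maximal weight of a module representing $E$. Lifting the highest weight vector gives a map $M(\mu)\to E$. This splits $E$ unless $\nu<\mu$ and the map is surjective. In particular $\cC$ has no self-extensions of simple objects.

In the non-split case, $\cL(E)$ is a quotient of $j_{\mu!}\cP_\mu^1$, which has no quotient $\IC_\nu$. So $\cL(E)$ does not split. For $\nu>\mu$ we argue dually with $j_{\nu*}$. Thus $\cL$ is bijective on $\Hom$ and injective on $\Ext^1$ between simple objects.

By induction on the length and the five lemma, the same holds for $\Hom(L(\mu),N)$ and $\Ext^1(L(\mu),N)$. Hence simple subobjects correspond. Passing to quotients, all subobjects correspond.

(2) The top layer of $W$ is semisimple, so it is the head. Suppose that $\rad W_n=W_{n-1}$. Let $H$ be the part of weights $\le n-2$ in the head of $W_{n-1}$. It is a Frobenius-stable direct summand of this head. We obtain a mixed quotient of $W_n$ which is an extension of $\gr_n^W$ by $H$.

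The class of this extension is Frobenius invariant. Its components between distinct simple objects vanish, because the relevant $\Ext$ groups have negative weights by Lemma \ref{pure}(2). Its other components vanish because the extension comes from $\cC$, by (1). So it splits. Since the head of $W_n$ is $\gr_n^W$, we get $H=0$, that is, $\rad W_{n-1}=W_{n-2}$. This proves the first assertion by induction, and the second is dual.
\end{proof}

\begin{lemm}\label{one}
Suppose that $\mu=\tau_{\alpha_i}\lambda\ne\lambda$, and let a finite set of simple modules containing $L(\lambda)$ and $L(\mu)$ be given. Then $M(\lambda)$ has a quotient in which $L(\lambda)$ and $L(\mu)$ occur once and no other member of the set occurs.
\end{lemm}

\begin{proof}
Choose $\beta$ so that $\Sigma$ contains all the given highest weights that are $\le\lambda$. Let $\mathcal N$ be the kernel of $j_{\lambda!}\cP_\lambda^1\to\IC_\lambda$. By \ref{simple}, its only composition factor whose support contains $Z_\mu$ is $\IC_\mu$, which occurs once. On $Z_\mu^\circ$ we have $\mathcal N=\IC_\lambda[-1]$. By Lemma \ref{pure}(1), this factor therefore has weight $-1$.

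Now $\gr_0^W=\IC_\lambda$ and $\gr_{-1}^W$ is semisimple. So $j_{\lambda!}\cP_\lambda^1$ has a quotient of length two with factors $\IC_\lambda$ and $\IC_\mu$. We conclude by Proposition \ref{rad}(1).
\end{proof}

\section{The character formula}\label{s6}

\subsection{Choice of a truncation}

Fix a non-critical $\lambda$ and $\beta_0\in Q^+$. It suffices to prove Theorem \ref{main} for the finite matrices indexed by $\Sigma_0=\{\nu\mid\lambda-\beta_0\le\nu\le\lambda\}$. In this section, $\e_\mu=0$ for $\mu\notin\Sigma_0$.

Choose $n$ such that every positive real root $\le\beta_0$ is some $\gamma_k^\pm$ with $k\le n$. On $\Sigma_0$, the matrices $\Theta_\pm$ are then reached after $n$ steps. Choose $\beta\ge\beta_0$ such that $\Sigma$ contains the highest weights of the heads of all $M_k^\pm(\nu)$, for $\nu\in\Sigma_0$ and $k\le n$. Then all terms of \eqref{ex1} and \eqref{ex2}, for these $\nu$ and $k$, have simple heads in $\cC$.

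For $N\in\cC$, set
\[
[N]=\sum_{j\ge0}\sum_{\mu\in\Sigma_0}\big[\rad^jN/\rad^{j+1}N:L(\mu)\big](-v)^j\e_\mu .
\]
For a mixed sheaf $\mathcal F$, set $\mathrm{wt}(\mathcal F)=\sum_{j,\mu}[\gr_{-j}^W\mathcal F:\IC_\mu](-v)^j\e_\mu$. The function $\mathrm{wt}$ is additive. By Proposition \ref{rad}(2), if $\cL(N)$ is mixed with a simple head of weight $a$, then
\begin{equation}\label{wt}
\mathrm{wt}(\cL(N))=(-v)^{-a}[N].
\end{equation}

\subsection{The lattices are mixed}

Fix $\nu\in\Sigma_0$. Take $m$ such that $s^{m-1}\cM_0(\nu)^\vee\subset\cM_0(\nu)$ in all weights of $\Sigma$. A lattice $\cM$ between $\cM_0$ and $\cM_0^\vee$ defines a subobject of the mixed sheaf $j_{\nu*}\cP_\nu^m=\cL(\cM_0^\vee/s^m)$. We call $\cM$ \emph{mixed} if this subobject is Frobenius-stable. By the choice of $m$, its cokernel under $s$ is $\cL(\cM/s\cM)$. This sheaf is then mixed, and its unique factor $\IC_\nu$ has weight $0$.

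\begin{lemm}\label{mixed}
For both words and all $k\le n$, the lattices $\cM_k$ and $\cM_k^\vee$ are mixed.
\end{lemm}

\begin{proof}
This is clear for $\cM_0^\vee$. The lattice $\cM_0$ corresponds to $j_{\nu!*}\cP_\nu^m$, so it is mixed too.

Assume the result for $k-1$, with $\cM_k\ne\cM_{k-1}$. Let $L'$ be the head of $N_k(\tau_{\gamma_k}\nu)$. It occurs once in $M_{k-1}(\nu)$. So $s\cM_k/s\cM_{k-1}$ is the smallest subobject of $M_{k-1}(\nu)$ having $L'$ as a composition factor. By Proposition \ref{rad}(1), the same description holds after applying $\cL$. Frobenius fixes the class of $\cL(L')$, so it preserves this subobject. Hence it preserves the subobject defined by $s\cM_k$, and also its inverse image under $s$. This inverse image is defined by $\cM_k$, by the choice of $m$.

Dually, $\cM_k^\vee/s\cM_{k-1}^\vee$ is the largest subobject of $\cM_{k-1}^\vee/s\cM_{k-1}^\vee$ in which $L'$ does not occur. So $\cM_k^\vee$ is mixed.
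\end{proof}

\subsection{Crossing a wall}

For either word, define a matrix $D_k$ by $D_k\e_\nu=[M_k(\nu)]$. The matrix $D=D_0$ does not depend on the word.

\begin{prop}\label{cross}
For $1\le k\le n$, we have $D_k=D_{k-1}\theta_{\gamma_k}$.
\end{prop}

\begin{proof}
Write $\tau=\tau_{\gamma_k}$. If $\tau\nu=\nu$, then $M_k(\nu)=M_{k-1}(\nu)$ and there is nothing to prove in the column $\nu$. Assume $\tau\nu\ne\nu$. By Lemma \ref{mixed}, the images of \eqref{ex1} and \eqref{ex2} under $\cL$ are sequences of mixed sheaves. Let $a$ be the weight of the head of $M_{k-1}(\nu)$, which is also the head of $N_k(\nu)$.

Apply Lemma \ref{one} to $M(\nu_{k-1})$, to the root $\alpha_{i_k}$, and to the twists of the $L(\mu)$, $\mu\in\Sigma$. Untwisting, we see that $M_{k-1}(\nu)$ has a quotient of length two in $\cC$ which contains the head $L'$ of $N_k(\tau\nu)$. So $L'$ lies in the first radical layer, and it has weight $a-1$ in \eqref{ex1}. As $s$ lowers weights by $2$, it has weight $a+1$ in \eqref{ex2}, where it is the head of $M_k(\nu)$. By additivity and \eqref{wt},
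\[
[M_{k-1}(\nu)]=[N_k(\nu)]-v[N_k(\tau\nu)],\qquad
[M_k(\nu)]=[N_k(\tau\nu)]-v[N_k(\nu)].
\]
The weight $\tau\nu$ is again moved by $\tau$, and $[N_k(\tau\nu)]=0$ if $\tau\nu\notin\Sigma_0$. On the span of the weights moved by $\tau$, let $\mathsf N\e_\nu=[N_k(\nu)]$. The two identities say that $D_{k-1}=\mathsf N(1-v\tau)$ and $D_k=\mathsf N(\tau-v)$. We conclude by \eqref{theta}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

By \eqref{wt} and Proposition \ref{cross}, $\mathrm{wt}(\cL(M_n^+(\nu)))$ is a power of $-v$ times $D\theta_{\gamma_1^+}\cdots\theta_{\gamma_n^+}\e_\nu$. Its coefficient of $\e_\nu$ is $1$. Hence it equals $D\Theta_+\e_\nu$.

The module $(\cM_n^-)^\vee/s$ is the contragredient of $M_n^-(\nu)$. It has a simple socle, and its socle layers are the radical layers of $M_n^-(\nu)$. By Lemma \ref{mixed} and Proposition \ref{rad}(2), the value of $\mathrm{wt}$ on it is $\overline{D\Theta_-\e_\nu}$.

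The inclusion $\cM_n^+\subset(\cM_n^-)^\vee$ induces a morphism between these two mixed sheaves. By Proposition \ref{meet}, its kernel and cokernel have no factor $\IC_\mu$ with $\mu\in\Sigma_0$. Therefore
\begin{equation}\label{key}
D\,\Theta_+=\overline D\;\overline{\Theta_-}.
\end{equation}

The matrix $D$ is unitriangular, with off-diagonal entries in $v\Z[v]$, and so is $P=D^{-1}$. Equation \eqref{key} says that $R=P\overline P^{\,-1}$. Thus $P=R\overline P$ and $R\overline R=1$. Two pairs of words can be treated with the same $\beta$, so they give the same $R$. If $P'$ is another solution, then $P^{-1}P'$ is bar invariant with off-diagonal entries in $v\Z[v]$, so $P'=P$. This proves (1).

By definition $D(-v)$ has entries in $\N[v]$, and $D(-1)$ is the matrix of the multiplicities $[M(\nu):L(\mu)]$. This proves (3). Inverting it and using Proposition \ref{sum}(2) proves (4).

For (2), let $\mathcal F$ be mixed and $d=\dim Z_\mu$. At a point $z\in Z_\mu^\circ$, set
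\[
\phi_\mu(\mathcal F)=\sum_{j,a}(-1)^j(-v)^a\dim\gr^W_{-d-a}H^{-d-j}(\mathcal F_z).
\]
This function is additive, and $\phi_\mu(j_{\nu!}\cP_\nu^1)=\delta_{\mu\nu}$. As $\mathrm{wt}(j_{\nu!}\cP_\nu^1)=D\e_\nu$, the matrix $(\phi_\mu(\IC_\nu))$ is $D^{-1}=P$. By Lemma \ref{pure}(1), only the terms with $a=j$ occur in $\phi_\mu(\IC_\nu)$. By Proposition \ref{loc}, their sum is $\sum_j\dim\Tor_j^{\fB}(\C,L(\nu))_\mu\,v^j$. \qed

\subsection{Consequence for integrable modules}

For $\lambda$ dominant, let $\widehat L(\lambda)$ be the simple highest weight module of Lusztig's quantum affine algebra with divided powers at $\zeta$. Let $\chi_\lambda$ be the Weyl--Kac character, and let $\chi_\lambda^{[\ell]}$ be obtained from it by $e^\mu\mapsto e^{\ell\mu}$.

\begin{coro}\label{integrable}
Let $\lambda$ be dominant and non-critical. Write $\lambda=\lambda'+\ell\lambda''$, with $\lambda''$ dominant and $0\le\langle\lambda',\alpha_i^\vee\rangle<\ell$ for all $i$. Then
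\[
\ch\widehat L(\lambda)=\chi_{\lambda''}^{[\ell]}\cdot\ch\fB\cdot\sum_\mu P_{\mu,\lambda'}(-1)e^\mu .
\]
\end{coro}

\begin{proof}
This is the usual argument for Steinberg's tensor product theorem. The $F_i^{(\ell)}$ kill the highest weight vector $\eta$ of $\widehat L(\lambda')$. By (Fr), $\widehat L(\lambda')=\ff\eta$. Its contravariant form is nondegenerate, so its restriction to the $E_i,F_i,K_i^{\pm1}$ is $L(\lambda')$.

Let $V''$ be the simple $\mathfrak g$-module of highest weight $\lambda''$, pulled back by the quantum Frobenius \cite[35.1.9]{L93}. On $\widehat L(\lambda')\otimes V''$, the $E_i$ and $F_i$ act only on the first factor. So every submodule has the form $\widehat L(\lambda')\otimes V'$. Stability under the $E_i^{(\ell)}$ and $F_i^{(\ell)}$ makes $V'$ a $\mathfrak g$-submodule. The tensor product is thus $\widehat L(\lambda)$. Since $\lambda'$ is non-critical, Theorem \ref{main} applies to it.
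\end{proof}

\section{The case of affine $\mathrm{SL}_2$}\label{s7}

Take $\mathfrak g$ of type $A_1^{(1)}$ and $\ell=3$. The opposite words are $r_1r_0r_1\cdots$ and $r_0r_1r_0\cdots$, with
\[
\gamma_k^+=\alpha_1+(k-1)\delta,\qquad\gamma_k^-=\alpha_0+(k-1)\delta .
\]
The weight $\lambda=2\Lambda_0+\Lambda_1$ has $(\lambda+\rho,\delta)=5$, so it is non-critical. We compute down to the depth $3\alpha_0+2\alpha_1$. The weights reached by the $\tau_\gamma$ are
\[
\mu_0=\lambda,\quad\mu_1=\lambda-2\alpha_1,\quad\mu_2=\lambda-\alpha_0-2\alpha_1,\quad\mu_3=\lambda-3\alpha_0-2\alpha_1 .
\]
With $z=v-v^{-1}$, formula \eqref{theta} gives, in this order,
\[
\Theta_+=\begin{pmatrix}1&0&0&0\\ z&1&0&0\\ -v^{-1}z&0&1&0\\ 0&0&0&1\end{pmatrix},\qquad
\Theta_-=\begin{pmatrix}1&0&0&0\\ 0&1&0&0\\ 0&z&1&0\\ z&vz&z&1\end{pmatrix}.
\]
For $C=\e_{\mu_0}+v\,\e_{\mu_1}+2v\,\e_{\mu_3}$, one finds
\[
\Theta_+^{-1}C=\e_{\mu_0}+v^{-1}\e_{\mu_1}+v^{-1}z\,\e_{\mu_2}+2v\,\e_{\mu_3}=\overline{\Theta_-^{-1}C}.
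\]
So $P_{\mu_1,\lambda}=v$, $P_{\mu_2,\lambda}=0$ and $P_{\mu_3,\lambda}=2v$. By Theorem \ref{main}, the product of $e^{-\lambda}\ch L(\lambda)$ with the Weyl--Kac denominator is, in this range,
\[
\big(1-e^{-2\alpha_1}-2e^{-3\alpha_0-2\alpha_1}\big)\big(1-e^{-3\alpha_0}\big)
=1-e^{-2\alpha_1}-e^{-3\alpha_0}-e^{-3\alpha_0-2\alpha_1}.
\]
The first three terms are those of the Weyl--Kac numerator of $\lambda$, and $\mu_3$ is dominant. Hence $\ch L(\lambda)=\chi_\lambda-\chi_{\mu_3}$ in all weights $\ge\mu_3$.

\begin{thebibliography}{BHR}
\bibitem[AJS]{AJS} H.~H. Andersen, J.~C. Jantzen, W. Soergel, \emph{Representations of quantum groups at a $p$-th root of unity and of semisimple groups in characteristic $p$: independence of $p$}, Ast\'erisque 220 (1994).
\bibitem[AK]{AK} H.~H. Andersen, M. Kaneda, Loewy series of modules for the first Frobenius kernel in a reductive algebraic group, \emph{Proc. London Math. Soc.} 59 (1989).
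\bibitem[BHR]{BHR} N. Bardy-Panse, A. H\'ebert, G. Rousseau, Twin masures associated with Kac--Moody groups over Laurent polynomials, arXiv:2210.07603.
\bibitem[Be]{Be} J. Beck, Convex bases of PBW type for quantum affine algebras, \emph{Comm. Math. Phys.} 165 (1994).
\bibitem[BB]{BB} A. Beilinson, J. Bernstein, A proof of Jantzen conjectures, \emph{Adv. Soviet Math.} 16 (1993).
\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[BGS]{BGS} A. Beilinson, V. Ginzburg, W. Soergel, Koszul duality patterns in representation theory, \emph{J. Amer. Math. Soc.} 9 (1996).
\bibitem[BFS]{BFS} R. Bezrukavnikov, M. Finkelberg, V. Schechtman, \emph{Factorizable sheaves and quantum groups}, Lecture Notes in Math. 1691 (1998).
\bibitem[CJ]{CJ} V. Chari, N. Jing, Realization of level one representations of $U_q(\hat{\mathfrak g})$ at a root of unity, \emph{Duke Math. J.} 108 (2001).
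\bibitem[Da]{Da} I. Damiani, The highest coefficient of $\det H_\eta$ and the center of the specialization at odd roots of unity for untwisted affine quantum algebras, \emph{J. Algebra} 186 (1996).
\bibitem[DLM]{DLM} D. Davis, I. Losev, C. Morton-Ferguson, A bar operation on the double affine Hecke algebra, arXiv:2609.23866.
\bibitem[DK]{DK} C. De Concini, V. Kac, Representations of quantum groups at roots of 1, Progr. Math. 92 (1990).
\bibitem[GR]{GR} S. Gaussent, G. Rousseau, Kac--Moody groups, hovels and Littelmann paths, \emph{Ann. Inst. Fourier} 58 (2008).
\bibitem[HP]{HP} A. H\'ebert, P. Philippe, On affine Kazhdan--Lusztig $R$-polynomials for Kac--Moody groups, arXiv:2410.04872.
\bibitem[He]{He} I. Heckenberger, Lusztig isomorphisms for Drinfel'd doubles of bosonizations of Nichols algebras of diagonal type, \emph{J. Algebra} 323 (2010).
\bibitem[HS]{HS} I. Heckenberger, H.-J. Schneider, \emph{Hopf algebras and root systems}, Math. Surveys Monogr. 247 (2020).
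\bibitem[KK]{KK} V. Kac, D. Kazhdan, Structure of representations with highest weight of infinite-dimensional Lie algebras, \emph{Adv. Math.} 34 (1979).
\bibitem[KS]{KS} M. Kapranov, V. Schechtman, Shuffle algebras and perverse sheaves, \emph{Pure Appl. Math. Q.} 16 (2020).
\bibitem[KT]{KT} M. Kashiwara, T. Tanisaki, Kazhdan--Lusztig conjecture for affine Lie algebras with negative level, \emph{Duke Math. J.} 77 (1995).
\bibitem[Ka]{Ka} S. Kato, On the Kazhdan--Lusztig polynomials for affine Weyl groups, \emph{Adv. Math.} 55 (1985).
\bibitem[KL]{KL} D. Kazhdan, G. Lusztig, Tensor structures arising from affine Lie algebras I--IV, \emph{J. Amer. Math. Soc.} 6--7 (1993--1994).
\bibitem[L80]{L80} G. Lusztig, Hecke algebras and Jantzen's generic decomposition patterns, \emph{Adv. Math.} 37 (1980).
\bibitem[L93]{L93} G. Lusztig, \emph{Introduction to quantum groups}, Progr. Math. 110 (1993).
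\bibitem[Mu]{Mu} D. Muthiah, Double-affine Kazhdan--Lusztig polynomials via masures, arXiv:1910.13694.
\bibitem[Sa]{Sa} W. Sawin, General multiple Dirichlet series from perverse sheaves, \emph{J. Number Theory} 262 (2024).
\end{thebibliography}
\end{document}
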